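% Claude. Autonomous unpublished manuscript
\magnification=\magstep1
\input amstex
\documentstyle{amsppt}
\pageheight{7in}
\topmatter
\title
Truth-table equivalence is not universal
\endtitle
\abstract
Primitive recursive equivalence, truth-table equivalence and Turing equivalence are pairwise incomparable under Borel reducibility.
In particular, none of them is a universal countable Borel equivalence relation. The reason is that a countable-to-one Borel function
between such degree structures computes its argument on a cone.
\endabstract
\endtopmatter

\document

\subhead {0. Introduction}\endsubhead

The standard reducibilities of computability theory give rise to countable Borel equivalence relations, and one can ask which of these are
universal, meaning that every countable Borel equivalence relation is Borel reducible to them \cite {DK, M2}. Polynomial time Turing equivalence is
universal \cite {M1}, and so is arithmetic equivalence (Slaman and Steel, see \cite {MSS}). Turing equivalence is not, by a recent theorem of
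Steifer \cite {S}. For primitive recursive equivalence $\equiv_{pr}$, truth-table equivalence $\equiv_{tt}$ and weak truth-table
equivalence $\equiv_{wtt}$ the question has, as far as I know, remained open. Steifer shows that the range of a countable-to-one Borel function preserving
$\equiv_T$ meets every Turing cone. That statement does not decide these cases, since a set can meet every Turing cone and miss a truth-table cone.

I will settle all three cases by proving

\proclaim {0.1. Theorem}
The relations $\equiv_{pr}$, $\equiv_{tt}$ and $\equiv_T$ are pairwise incomparable under Borel reducibility, and the same holds with
$\equiv_{wtt}$ in place of $\equiv_{tt}$. Hence none of these relations is universal.
\endproclaim

\noindent It follows from a case of Martin's conjecture for these reducibilities. Throughout, a cone is a set of the form $\{x:w\leq_{pr}x\}$.

\proclaim {0.2. Theorem}
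Let $\leq_r$ be any of the reducibilities listed at the end of this section. Let $f$ be a countable-to-one Borel function, defined on a cone,
such that $x\equiv_{pr}y$ implies $f(x)\equiv_r f(y)$. Then $x\leq_r f(x)$ for all $x$ in some cone.
\endproclaim

\noindent The same theorem yields continuum many pairwise incomparable weakly universal countable Borel equivalence relations. Thomas \cite {T}
had obtained such a family from Martin's conjecture.

The plan of the proof resembles an argument of Zapletal \cite {Z, Lemma 1.4}. To show that an intermediate extension of a forcing with $I$-positive Borel sets recovers the
generic real, he first produces for each infinite $z\subset\omega$ a positive set on which the intermediate object displays $z$ as a pattern of genericity and
non-genericity. He then uses the freedom in the choice of $z$ to diagonalize against the generators of the ideal $I$. Here $I$ is generated by the complements of cones,
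and the intermediate object is $f(x)$. The pattern is carried by a group action in place of a tower of models: the $n$-th of certain coordinates is a copy of a
fixed coordinate if $n\in z$, and is random over it otherwise.

The difficulty is to read the pattern by a truth table, although the function $f$ is not assumed to be uniform in any sense. For this I combine
self-correction by majority vote, as in \cite {BLR}, with two commuting groups having spectral gap, as in \cite {P}. The diagonalization is done by a variant of
Davis's perfect set game. Its conclusion, Lemma 1.6, is due to Lutz and Siskind \cite {LS} in the case of Turing degrees. For Turing invariant
functions, the case $r=T$ of Theorem 0.2 is essentially the combination of \cite {S} and \cite {LS}, and I make no claim to it.

I work in ZFC and refer to \cite {K} for Borel determinacy and the Lusin--Novikov theorem. Reals are elements of $2^\omega$, identified with subsets of $\omega$.
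A reducibility $\leq_r$ is given by a countable family of $r$-functionals, with $y\leq_r x$ if $y=\Phi(x)$ for one of them. It also comes with a
family of functions, called its bounds. The following are considered.

\roster
\item $r=\Cal K$ is a countable class of total functions on the integers which contains the primitive recursive functions and is closed under composition and
primitive recursion. The functionals have the form $\Phi(x)(n)=k(n,x\restriction h(n))$ with $h,k\in\Cal K$, and the bounds are the unary functions in $\Cal K$.
The primitive recursive functions give $\leq_{pr}$ and the computable functions give $\leq_{tt}$.
\item $r=wtt$. The functionals are the Turing functionals whose queries, on every oracle, are bounded by a fixed computable function of the input.
The bounds are the computable functions.
\item $r=T$. All Turing functionals are allowed, and every function is a bound.
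\endroster

\noindent Each $\leq_r$ is a Borel quasiorder containing $\leq_{pr}$, in which $x\oplus y$ is a least upper bound of $x$ and $y$.

\subhead {1. The results}
\endsubhead

Call a set of reals positive if it meets every cone. The first lemma is Martin's cone theorem \cite {Ma}.

\proclaim {1.1. Lemma}
A positive Borel set which is closed under $\equiv_{pr}$ contains a cone.
\endproclaim

\demo {Proof}
Let two players alternate bits, the first one winning if the resulting real is in the set. One of them has a winning strategy $\sigma$.
If $\sigma\leq_{pr}w$, then the outcome of $\sigma$ against the moves $w$ is $\equiv_{pr}$-equivalent to $w$. So the cone above $\sigma$ is contained in the set or in its complement,
and positivity excludes the latter. \qed
\enddemo

Let $\Gamma=F_0\times F_1$, where each $F_i$ is a free group on four generators $a_i,b_i,c_i,d_i$, and write $e$ for the identity.
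Number $\Gamma$ so that its operations are primitive recursive, and identify $2^\Gamma$ with the reals. The group acts on $2^\Gamma$ by
$(\gamma u)(\delta)=u(\delta\gamma)$, and always $\gamma u\equiv_{pr}u$. Put $g_n=b_0^na_0b_0^{-n}$.

Let $S_i$ be an alphabet of nine letters, standing for the generators of $F_i$, their inverses, and $e$. The two alphabets are taken to be disjoint.
A word is a nonempty finite sequence of letters from a single alphabet. It acts as the product of its letters, and it has a formal inverse of the same length.
For a function $\xi$ let $P_i\xi(u)=\frac19\sum_{s\in S_i}\xi(su)$. Thus $P_i^n1_B(u)$ is the fraction of the words $t\in S_i^n$ for which $tu\in B$.
Let $\rho=(5+2\sqrt3)/9$, which is less than $1$.

\proclaim {1.2. Lemma}
For every $z\subset\omega$ there are a closed $\Gamma$-invariant set $X_z\subset2^\Gamma$ and an invariant Borel probability measure $\mu$ on it such that

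\roster
\item the set $D_n=\{u\in X_z:(g_nu)(e)\neq u(e)\}$ is empty if $n\in z$, and has measure $1/2$ if $n\notin z$
\item for every Borel set $B\subset X_z$, every $i\in2$ and every $n$,
$$\mu\{u:|P_i^n1_B(u)-\mu(B)|>1/16\}\leq256\,\rho^{2n}\mu(B).$$
\endroster
\endproclaim

\demo {Proof}
Let $H$ be the subgroup generated by $\{g_n:n\in z\}$. The elements $g_n$ are freely independent, so $g_n\in H$ exactly when $n\in z$. Let $X_z$ consist of the
functions which are constant on each coset $H\delta$, and let $\mu$ assign independent fair bits to the cosets. The action permutes the cosets, so it preserves
$X_z$ and $\mu$. Item (1) follows because $(g_nu)(e)=u(g_n)$.

For (2), let $L_i$ be the subgroup generated by $c_i$ and $d_i$. It acts freely on the cosets. Indeed, suppose that $\gamma\in L_i$ and $\delta\gamma\delta^{-1}\in H$.
The retraction of $\Gamma$ onto $L_0\times L_1$ which kills $a_0,b_0,a_1,b_1$ kills $H$ and fixes $\gamma$, and so $\gamma=e$. As $L_i$ is torsion free,
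it also acts freely on the nonempty finite sets of cosets.

For such a set $K$ let $W_K(u)=\prod_{k\in K}(-1)^{u(k)}$. These functions form an orthonormal basis of the space $L^2_0(\mu)$ of functions with mean zero, and
$W_K(\gamma u)=W_{K\gamma}(u)$. On this space, the four summands of $9P_i$ belonging to $c_i^{\pm1},d_i^{\pm1}$ therefore add up to a direct sum of copies of the
adjacency operator of the $4$-regular tree. That operator has norm $2\sqrt3$ \cite {Ke}. The other five summands are unitary, so $P_i$ has norm at most $\rho$ on $L^2_0(\mu)$.
Hence $\|P_i^n1_B-\mu(B)\|_2^2\leq\rho^{2n}\mu(B)$, and Chebyshev's inequality gives (2). \qed
\enddemo

Fix an integer $m\geq1$ such that $2\cdot18\cdot256\sum_{n\geq m}\rho^{2n}\leq1/2$.

\proclaim {1.3. Lemma}
Every Borel set $B\subset X_z$ of measure at most $1/64$ is contained in a Borel set $B^*\subset X_z$ of measure at most $1/32$ such that
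$P_i^n1_{B^*}(su)\leq1/8$ whenever $u\in X_z\setminus B^*$, $s\in S_0\cup S_1$, $i\in2$ and $n\geq m$.
\endproclaim

\demo {Proof}
Let $B_0=B$. Let $B_{k+1}$ be the union of $B$ with the set of all $u$ such that $P_i^n1_{B_k}(su)>1/8$ for some letter $s$, some $i\in2$ and some $n\geq m$.
This operation is monotone, so the sets $B_k$ increase. If $\mu(B_k)\leq1/32$, then Lemma 1.2(2), the invariance of $\mu$ and the choice of $m$ give
$\mu(B_{k+1})\leq\mu(B)+\mu(B_k)/2\leq1/32$.

Let $B^*=\bigcup_kB_k$. If $P_i^n1_{B^*}(su)>1/8$, then this finite average exceeds $1/8$ already for some $B_k$, and so $u\in B_{k+1}\subset B^*$. \qed
\enddemo

The heart of the paper is the fact that the pattern $z$ remains legible in every countable-to-one image of $X_z$.

\proclaim {1.4. Lemma}
Suppose that $\phi:X_z\to2^\omega$ is a countable-to-one Borel function such that $\phi(\gamma u)\equiv_r\phi(u)$ for all $\gamma\in\Gamma$ and $u\in X_z$.
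Then $z\leq_r\phi(u)$ for some $u\in X_z$.
\endproclaim

\demo {Proof}
By the Lusin--Novikov theorem, $X_z$ splits into countably many Borel pieces on each of which $\phi$ is injective. Prefixing $0^k1$ to the values on the $k$-th piece
does not change their degrees. So I may assume that $\phi$ is injective.

The $r$-functionals are closed under three operations: definition by cases along a finite clopen partition, composition, and bitwise majority of an odd number
of functionals. For partial functionals the last two are understood as follows. In a composition, each query of the outer functional is answered by running the inner one.
In a majority, the computations run in parallel until more than half of them have returned the same bit.

\proclaim {1.5. Claim}
There are a Borel set $B^*\subset X_z$ of measure at most $1/32$, a continuous function $\chi:2^\omega\to2$, and finitely many basic $r$-functionals with the
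following property. One can assign to each word $v$, primitive recursively, a term $\Psi_v$ built from the basic functionals by composition and majority, so that

\roster
\item $\chi(\phi(u))=u(e)$ whenever $u\notin B^*$
\item $\Psi_v(\phi(u))=\phi(vu)$ whenever $u\notin B^*$ and $vu\notin B^*$.
\endroster
\endproclaim

Grant the claim for the moment, and regard $g_n$ as a word over $S_0$. Define a functional $\Theta$ as follows. On an oracle $y$ and an input $n\geq1$,
compute in parallel for all $t\in S_1^n$ the two bits
$$\chi(\Psi_t(y))\qquad\text{and}\qquad\chi(\Psi_{g_n}(\Psi_t(y))).$$
Return $1$ if they are found to be equal for more than $3/4$ of the words $t$. Return $0$ if they are found to differ for at least $1/4$ of them.
The two cases exclude each other, and if all the computations halt then one of them occurs. On the input $0$ return $0$.

Let me check that $\Theta$ is an $r$-functional. This is clear if $r=T$. Otherwise choose a strictly increasing bound $h$ of $r$ such that every basic functional
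computes its first $N$ bits from the first $h(N)$ bits of the oracle. A term with $j$ occurrences of basic functionals then needs only
$h^{(j)}(N)$ bits, where $h^{(j)}$ is the $j$-th iterate. The function $\chi$ reads a fixed number of bits, the sizes of the terms are primitive recursive in $n$, and
iteration is a primitive recursion. So the queries of $\Theta$ are limited by a bound of $r$, which settles the case $r=wtt$. If $r=\Cal K$, then all the computations halt. Moreover, the evaluation of the
terms on finite strings of the indicated length is primitive recursive in $h$ and the finitely many functions from $\Cal K$ defining the basic functionals. So $\Theta$ is a $\Cal K$-functional.

Now let $U_n=B^*\cup g_n^{-1}B^*$, a set of measure at most $1/16$. By Lemma 1.2(2) and the Borel--Cantelli lemma, there is a point $u\in X_z\setminus B^*$ such that for all but
finitely many $n$,
$$P_1^n1_{U_n}(u)\leq1/8\qquad\text{and}\qquad P_1^n1_{D_n}(u)\geq\mu(D_n)-1/16.$$
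Consider such an $n\geq1$ and run $\Theta$ on the oracle $\phi(u)$. If $tu\notin U_n$, then by the claim the two bits computed for $t$ are $(tu)(e)$ and $(g_ntu)(e)$, and they differ
exactly when $tu\in D_n$. If $n\in z$ then $D_n$ is empty, the bits are equal for at least $7/8$ of the words, and the output is $1$. If $n\notin z$ then they differ
for at least $7/16-1/8>1/4$ of the words, and the output is $0$. After $\Theta$ is corrected on finitely many inputs, it witnesses $z\leq_r\phi(u)$.

It remains to prove the claim. Since $\phi$ is injective, it sends Borel sets to Borel sets, and these can be approximated by clopen sets in the image measure.
So every Borel subset of $X_z$ is arbitrarily close in measure to the $\phi$-preimage of a clopen set. This gives a continuous $\chi$ with $\chi(\phi(u))=u(e)$
outside a set of arbitrarily small measure.

Similarly, fix a word $v$. The countably many Borel sets $\{u:\Phi(\phi(u))=\phi(vu)\}$, where $\Phi$ is an $r$-functional, cover $X_z$. Make them disjoint, keep finitely many
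of them, and approximate these by the preimages of disjoint clopen sets. A definition by cases then gives a single $r$-functional $\Psi_v$ with
$\Psi_v(\phi(u))=\phi(vu)$ outside a set of arbitrarily small measure.

Do this for $\chi$ and for all words of length at most $m$, in such a way that the union $B$ of the exceptional sets has measure at most $1/64$.
These $\Psi_v$ are the basic functionals. Let $B^*\supset B$ be given by Lemma 1.3. Then (1) holds, and (2) holds for the words of length at most $m$.

The terms for longer words are defined by recursion on length, for both alphabets at once. Let $v=v's$ be a word over $S_i$, where $s$ is a letter and $v'$ has length $n\geq m$.
Let $\Psi_v$ be the majority of the $9^n$ terms
$$\Psi_{t^{-1}}\circ\Psi_{v'}\circ\Psi_s\circ\Psi_t,\qquad t\in S_{1-i}^n.$$
This assignment of terms is primitive recursive. To verify (2), suppose that $u,vu\notin B^*$. Since $F_0$ and $F_1$ commute, the term indexed by $t$ is meant to follow the path
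$$u,\qquad tu,\qquad stu=t(su),\qquad v'stu=t(vu),\qquad vu.$$
Apply Lemma 1.3 at $u$ with the letters $e$ and $s$, and at $vu$ with the letter $e$. Each of the three middle points belongs to $B^*$ for at most $1/8$ of the words $t$.
So for at least $5/8$ of the words the whole path avoids $B^*$, and for these words the induction hypothesis shows that the composition sends $\phi(u)$ to $\phi(vu)$.
The majority therefore does the same. \qed
\enddemo

The invariance of $\phi$ is needed to keep the information in $\phi(u)$ within reach of a truth table. For comparison, choose increasing even numbers $k_n$ dominating all computable
functions, and consider the reals $\{k_n+w(n):n\in\omega\}$ for $w\in2^\omega$. Every real is Turing reducible to one of them. However, for large $n$
a given weak truth-table functional produces at most $2^n$ strings of length $2n$ from them. So almost no real is weak truth-table reducible to any of them.

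The next lemma is the diagonalization. A winning strategy plays the part of the projective uniformization in \cite {Z}: it selects a point in each cone, and
uses a different pattern for each base.

\proclaim {1.6. Lemma}
Let $f$ be a Borel function on a cone $C$ such that $x\equiv_{pr}y$ implies $f(x)\equiv_rf(y)$. Suppose that for every real $z$ the set
$A_z=\{x\in C:z\leq_rf(x)\}$ is positive. Then $x\leq_rf(x)$ on a cone.
\endproclaim

\demo {Proof}
By recursion let $N_n=2\prod_{k<n}4^{l_k+1}$, and let $l_n$ be the least number with $2^{l_n}>N_n$. Consider the following game. In round $n$,
player I plays a bit $x(n)$ and offers an ordered pair of distinct binary strings $s_n^0,s_n^1$ of length $l_n$. Player II answers with a bit $w(n)$, thereby
choosing the string $s_n^{w(n)}$. Let $z$ be the concatenation of the chosen strings. Player I wins if $w\leq_{pr}x$ and $x\in A_z$.
This is a Borel game. The moves come from finite sets given primitive recursively, so strategies can be coded by reals in the obvious way.

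Player II has no winning strategy. Let $\sigma$ be any strategy for him. A situation in round $n$ consists of the moves of the earlier rounds together with the
bit $x(n)$; there are at most $N_n$ situations. Say that a string of length $l_n$ is rejected in a situation if no offer makes $\sigma$ choose it.
At most one string is rejected in each situation, since two of them could be offered together. So some string $s_n$ of length $l_n$ is rejected in no situation.
Let $z$ be the concatenation of the strings $s_n$, and use the positivity of $A_z$ to find $x\in A_z$ with $\sigma\oplus z\leq_{pr}x$. Let player I play the bits of $x$,
and in round $n$ make the first offer from which $\sigma$ chooses $s_n$. All searches here are bounded, so the whole run is primitive recursive in
$\sigma\oplus z\oplus x$. Thus $w\leq_{pr}x$, and player I wins.

By Borel determinacy, player I has a winning strategy $\tau$. For every real $w$, let $x_w$ and $z_w$ be the reals produced when $\tau$ plays against the moves $w$. Then
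$$w\leq_{pr}x_w\leq_{pr}\tau\oplus w,\qquad z_w\leq_rf(x_w),\qquad w\leq_{pr}\tau\oplus z_w.$$
The last inequality holds because the two strings in each offer are distinct, so that the run can be reconstructed from $\tau$ and $z_w$ round by round.

By Lemma 1.1 there is a cone of reals $w$ such that $w\in A_\tau$ and $\tau\leq_{pr}w$. For these, $x_w\equiv_{pr}w$, and so $z_w\leq_rf(w)$. Since also
$\tau\leq_rf(w)$, it follows that $w\leq_{pr}\tau\oplus z_w\leq_rf(w)$. \qed
\enddemo

Theorem 0.2 is now immediate. Let $f$ be as in its statement, let $z$ be any real, and let $w$ be any real in the domain of $f$. The function $\phi(u)=f(w\oplus u)$ on $X_z$
satisfies the assumptions of Lemma 1.4, so $w\oplus u\in A_z$ for some $u$. Hence every set $A_z$ is positive, and Lemma 1.6 applies.

In the next two lemmas, $\leq_q$ and $\leq_r$ are any two reducibilities from the list.

\proclaim {1.7. Lemma}
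Let $f$ be a Borel reduction of $\equiv_q$, restricted to a cone $C$, to $\equiv_r$. Then

\roster
\item the restriction of $\equiv_r$ to some cone is Borel reducible to $\equiv_q$
\item $x\leq_rf(x)\leq_qx$ on a cone.
\endroster
\endproclaim

\demo {Proof}
The function $f$ is countable-to-one, so by Theorem 0.2 there is a cone $C_0\subset C$ on which $x\leq_rf(x)$. Let $R=\{y:\exists x\in C\ f(x)\equiv_ry\}$.
Each $y$ has only countably many witnesses. By the Lusin--Novikov theorem, $R$ is Borel and there is a Borel function $g:R\to C$ with $f(g(y))\equiv_ry$.
This function reduces $\equiv_r$ on $R$ to $\equiv_q$. The set $R$ is closed under $\equiv_{pr}$, and it is positive because it contains $x\oplus f(x)$ for every
$x\in C_0$. By Lemma 1.1 it contains a cone, which proves (1).

Theorem 0.2 applied to $g$ gives a cone $C_1\subset R$ on which $y\leq_qg(y)$. Let $x\in C_0\cap C_1$ and $y=x\oplus f(x)$. Then $y\in C_1$ and
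$f(g(y))\equiv_ry\equiv_rf(x)$, so $g(y)\equiv_qx$. Thus $f(x)\leq_qy\leq_qg(y)\leq_qx$, which proves (2). \qed
\enddemo

In particular, every Borel reduction of $\equiv_r$ to itself fixes all degrees in a cone, and so two disjoint copies of $\equiv_r$ do not reduce to one.

\proclaim {1.8. Lemma}
Suppose that some bound $h$ of $q$ is not eventually dominated by any bound of $r$. Then neither of $\equiv_q$ and $\equiv_r$ is Borel reducible to the other.
\endproclaim

\demo {Proof}
Suppose otherwise. Using Lemma 1.7(1) if necessary, find a Borel reduction $f$ of $\equiv_q$, restricted to a cone, to $\equiv_r$. By Lemma 1.7(2)
there is a cone $C$ on which $x\leq_rf(x)\leq_qx$.

The assumption implies $r\neq T$, so the queries of each $r$-functional are limited by a bound of $r$. List these functionals as $\Phi_j$ for $j\in\omega$, and choose distinct
numbers $n_j$ such that on the input $n_j$ the functional $\Phi_j$ queries only numbers below $h(n_j)$. For a number $n$ and a binary string $s$, let
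$d(n,s)=1-\Phi_j(s)(n)$ if $n=n_j$, the length of $s$ is $h(n)$, and this computation halts. Otherwise let $d(n,s)=0$.

Choose $x\in C$ such that $d$ and the graph of $h$, viewed as reals, are primitive recursive in $x$. Define $y(n)=d(n,f(x)\restriction h(n))$.
By construction $y\neq\Phi_j(f(x))$ for every $j$, and so $y\not\leq_rf(x)$.

On the other hand, $y\leq_qx\oplus f(x)$. If $q=T$ this holds because $x$ computes $h$, and in the other cases it holds because $h$ is a bound of $q$.
Therefore $x\oplus y\equiv_qx$. Since $x\oplus y\in C$, it follows that $y\leq_rf(x\oplus y)\equiv_rf(x)$, which is impossible. \qed
\enddemo

A countable Borel equivalence relation is weakly universal if every countable Borel equivalence relation has a countable-to-one Borel homomorphism into it.

\proclaim {1.9. Example}
There are continuum many weakly universal countable Borel equivalence relations which are pairwise incomparable under Borel reducibility.
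\endproclaim

\demo {Proof}
For a real $p$ let $\Cal K_p$ be the class of functions computable from $p$. Under a primitive recursive numbering of the free group on two generators,
$\equiv_{\Cal K_p}$ contains the orbit relation of the shift action of that group on its subsets. The latter relation is universal (see \cite {DK}), so the former is weakly universal.

Take a perfect set of reals any two of which are mutually arithmetically Cohen generic \cite {K, 19.1}. If $p\neq p'$ are in this set, then the increasing enumeration of $p$
is not eventually dominated by any function in $\Cal K_{p'}$. Lemma 1.8 applies. \qed
\enddemo

Theorem 0.1 is another instance of Lemma 1.8. The Ackermann function is a bound of $tt$ and of $wtt$, and no primitive recursive function eventually dominates it.
This makes $\equiv_{pr}$ incomparable with $\equiv_{tt}$ and with $\equiv_{wtt}$. Next, take a function which no computable function eventually dominates. It is a bound of $T$,
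and this makes $\equiv_T$ incomparable with each of the other three relations. So for each of the four relations there is a countable Borel equivalence relation
not reducible to it, and none of them is universal.

I close with the limits of the method. Both $\equiv_T$ and $\equiv_{tt}$ reduce to many-one equivalence, by the jump and by the truth-table cylinder respectively, and so by
Theorem 0.1 both are strictly below it. Whether many-one equivalence is universal is not decided here, since many-one reductions cannot take a majority vote;
Day and Marks \cite {DM} show that it is universal if a question of Slaman and Steel has a positive answer. For elementary recursive reducibility the cone theorem and the majority vote are both available,
but the iteration in Lemma 1.4 leads out of the class. Is elementary recursive equivalence universal?

\Refs\widestnumber\key{MSS}
\ref
 \key BLR
 \by M. Blum, M. Luby and R. Rubinfeld
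 \paper Self-testing/correcting with applications to numerical problems
 \jour J. Comput. System Sci.
 \vol 47
 \yr 1993
 \pages 549--595
\endref
\ref
 \key DK
 \by R. Dougherty and A. S. Kechris
 \paper How many Turing degrees are there?
 \paperinfo arXiv:math/0001173
\endref
\ref
 \key DM
 \by A. R. Day and A. S. Marks
 \paper On a question of Slaman and Steel
 \paperinfo arXiv:2004.00174
\endref
\ref
 \key K
 \by A. S. Kechris
 \book Classical Descriptive Set Theory
 \yr 1995
 \publ Springer-Verlag
 \publaddr New York
\endref
\ref
 \key Ke
 \by H. Kesten
 \paper Symmetric random walks on groups
 \jour Trans. Amer. Math. Soc.
 \vol 92
 \yr 1959
 \pages 336--354
\endref
\ref
 \key LS
 \by P. Lutz and B. Siskind
 \paper Part 1 of Martin's Conjecture for order-preserving and measure-preserving functions
 \paperinfo arXiv:2305.19646
\endref
\ref
 \key M1
 \by A. S. Marks
 \paper The universality of polynomial time Turing equivalence
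 \paperinfo arXiv:1601.03343
\endref
\ref
 \key M2
 \bysame
 \paper Uniformity, universality, and computability theory
 \paperinfo arXiv:1606.01976
\endref
\ref
 \key MSS
 \by A. S. Marks, T. A. Slaman and J. R. Steel
 \paper Martin's conjecture, arithmetic equivalence, and countable Borel equivalence relations
 \paperinfo arXiv:1109.1875
\endref
\ref
 \key Ma
 \by D. A. Martin
 \paper The axiom of determinateness and reduction principles in the analytical hierarchy
 \jour Bull. Amer. Math. Soc.
 \vol 74
 \yr 1968
 \pages 687--689
\endref
\ref
 \key P
 \by S. Popa
 \paper On the superrigidity of malleable actions with spectral gap
 \jour J. Amer. Math. Soc.
 \vol 21
 \yr 2008
 \pages 981--1000
\endref
\ref
 \key S
 \by T. Steifer
 \paper On the nonuniversality of Turing equivalence
 \paperinfo arXiv:2612.13960
\endref
\ref
 \key T
 \by S. Thomas
 \paper Martin's conjecture and strong ergodicity
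 \jour Arch. Math. Logic
 \vol 48
 \yr 2009
 \pages 749--759
\endref
\ref
 \key Z
 \by J. Zapletal
 \paper Forcing with ideals generated by closed sets
 \paperinfo arXiv preprint, September 2001
\endref
\endRefs
\enddocument
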